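\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\pair}[2]{\langle#1,#2\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}

\begin{document}

\title[Hereditary Approximation and Euclidean Distances]
{Hereditary Approximation and the Growth of Euclidean Distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d_n(X)$ be the supremum of the distances to $\ell_2^n$ of the
$n$-dimensional subspaces of a Banach space $X$. We prove that $X$ has
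a subspace without the approximation property if
$d_n(X)\ge\exp(c\sqrt{\log n\log\log n})$ for some $c>0$ and all large
$n$. No lower bound of the form $\exp(o(\sqrt{\log n}))$, and in
particular no power of $\log n$, has this consequence. Thus the
critical exponent in the scale $\exp((\log n)^\alpha)$ is $1/2$. We
also obtain the sharp relation between the lower and upper growth
exponents of $d_n(X)$ for spaces with the hereditary approximation
property. The proof combines Szankowski's trace construction with a
Gaussian selection of biorthogonal systems under linear constraints.
\end{abstract}
\maketitle

\section{Introduction}

A Banach space has the \emph{approximation property} (AP) if its
identity is a limit of bounded finite-rank operators, uniformly on
compact sets. When all its closed subspaces have the AP, it is said to
have the \emph{hereditary approximation property} (HAP). Spaces with
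the HAP are close to Hilbert space, and the usual measure of this
closeness for an infinite-dimensional space $X$ is the sequence
\[
 d_n(X)=\sup\{d(E,\ell_2^n):E\subset X,\ \dim E=n\}
\]
of Banach--Mazur distances. Szankowski~\cite{Szankowski} proved in 1978
that a space with the HAP has type $p$ for all $p<2$ and cotype $q$
for all $q>2$. Consequently,
\begin{equation}\label{eq:near}
 \log d_n(X)=o(\log n)\qquad\text{if $X$ has the HAP}.
\end{equation}

The distances need not be bounded. Johnson~\cite{Johnson} found
non-Hilbertian spaces with the HAP, among them certain $\ell_2$-sums
of spaces $\ell_{p_k}^{m_k}$. Pisier~\cite{Pisier} established the HAP
for weak Hilbert spaces, and Johnson and Szankowski~\cite{JStrace}
extended his method to the larger class of $\Gamma$-spaces. They also
showed in~\cite{JS} that $X$ has the HAP whenever $d_n(X)$ tends to
infinity slowly enough.

This paper concerns the converse problem: how fast must $d_n(X)$ grow
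in order to force a subspace without the AP? The natural candidate has
been a rate near $\log n$, which figures in the questions at the end
of~\cite{JS}. For every $\beta>1$ there are spaces without the AP for
which $d_n=O((\log n)^\beta)$, see~\cite{Reinov}. Moreover, Anisca and
Chlebovec~\cite[Theorem~1.1]{AC} proved that a space $X$ of cotype~2
which has the form $\ell_2(Z)$ fails the HAP if
$d_n(X)\ge c(\log n)^\beta$ for some $c>0$, some $\beta>1$, and all
large $n$. For spaces with no additional structure, we know of no
earlier improvement of~\eqref{eq:near}.

The next two theorems show that the rate for arbitrary Banach spaces
is neither polynomial nor logarithmic.

\begin{theorem}\label{thm:main}
If an infinite-dimensional Banach space $X$ has the HAP, then
\[
 \liminf_{n\to\infty}\frac{\log d_n(X)}{\sqrt{\log n\,\log\log n}}=0.
\]
\end{theorem}

\begin{theorem}\label{thm:example}
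For every sequence of positive numbers $\eta_n\to0$ there is a
reflexive space $X$ of cotype~2, with a $1$-unconditional basis and
the HAP, such that
\[
 d_n(X)\ge\exp\bigl(\eta_n\sqrt{\log n}\bigr)
 \qquad\text{for all large $n$}.
\]
\end{theorem}

Thus the condition that $d_n(X)\ge\exp((\log n)^\alpha)$ for all large
$n$ forces a subspace without the AP when $\alpha>1/2$, and does not
when $\alpha<1/2$. At the critical exponent, the two theorems differ
by a factor $\sqrt{\log\log n}$ in $\log d_n(X)$, which we have not
been able to remove. Its origin is explained in Remark~\ref{rem:gap}.

The proof gives more than the critical exponent. Let $\alpha(X)$ and
$\beta(X)$ be the lower and upper limits of
\[
 \frac{\log(1+\log d_n(X))}{\log\log n}.
\]
Both belong to $[0,1]$. In Corollary~\ref{cor:exponents} we show that
the HAP implies
\[
 \alpha(X)\le\frac{\beta(X)}{1+\beta(X)},
\]
and that equality is possible for every value of $\beta(X)$. In
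particular, regular growth $\log d_n(X)=(\log n)^{\alpha+o(1)}$ is
incompatible with the HAP for every $\alpha>0$. Together with the
theorem of Anisca and Chlebovec, Theorem~\ref{thm:example} also shows
that the HAP does not pass from $X$ to $\ell_2(X)$.

We now outline the proof of Theorem~\ref{thm:main}. The subspace
without the AP is built, as in~\cite{Enflo,Szankowski}, by comparing
normalized traces on consecutive levels of a binary tree. We use a
version of Szankowski's scheme, which needs four biorthogonal systems
of size $2^n$ at level $n$. In each system, random sums of the
functionals must be small along one partition of the index set, and
random sums of the vectors along several transverse partitions.

The difficulty is to place all these systems in $X$. The system at
level $n$ has to be biorthogonal to about $2^n$ vectors and
functionals chosen before it. The usual basic sequence argument
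achieves this by passing to a subspace whose codimension is
exponential in $2^n$. A lower bound for $d_n(X)$ says nothing about
the $2^n$-dimensional subspaces of such a subspace, which may be
uniformly Euclidean. The asymptotically Hilbertian space without the
AP in~\cite{CGJ} illustrates that a construction can nevertheless be
possible.

We obtain each system from a much larger family of vectors. Let $r$ be
a fixed power of $2^n$, up to a constant. If $d_n(X)$ grows quickly,
then there is $j\le\log r$ for which the type~2 constant of $X$ or
$X^*$ on $r^j$ vectors is much larger than the constants on $r^{j-1}$
and on $r^9$ vectors. We divide an extremal family into $r$ groups and
take Gaussian combinations within the groups, in the spirit of the
blocking arguments of Amir and Milman~\cite{AM}. The comparison with
$r^{j-1}$ gives the estimates for the random sums. The comparison with
$r^9$ shows that $r^9$ linear conditions may be imposed on each
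Gaussian coefficient vector with almost no loss in the pairing between
vector and functional. These conditions give exact biorthogonality,
both within the new system and with all the earlier ones.

Section~\ref{sec:prelim} collects the facts that we use about Gaussian
averages and the AP. The biorthogonal systems are selected in
Section~\ref{sec:systems} and assembled in
Section~\ref{sec:subspace}. The examples are studied in
Section~\ref{sec:examples}. Section~\ref{sec:proofs} contains the
proofs of the two theorems and of their corollaries.

\section{Preliminaries}\label{sec:prelim}

Banach spaces may be real or complex, subspaces are closed, and $X$ is
always infinite dimensional. Logarithms are natural. The symbol
$(Z,Z')$ stands for either of the pairs $(X,X^*)$ and $(X^*,X)$, with
the canonical bilinear pairing. Each member of such a pair norms the
other. The scalar product of $\R^k$ is written $\xi\cdot\zeta$, and
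$(e_i)$ is its standard basis. Maps defined on $\R^k$ are real linear.

Let $(\gamma_i)$ be independent real standard Gaussian variables and
$(\varepsilon_i)$ independent random signs. For a finite family
$(z_i)$, put
\[
 G(z_i)=\Bigl(\E\Bigl\|\sum_i\gamma_iz_i\Bigr\|^2\Bigr)^{1/2},\qquad
 R(z_i)=\Bigl(\E\Bigl\|\sum_i\varepsilon_iz_i\Bigr\|^2\Bigr)^{1/2}.
\]
Then $R(z_i)\le2G(z_i)$. By the contraction principle, neither
quantity increases when the $z_i$ are multiplied by real scalars of
modulus at most one. For complex scalars they increase by a factor of
at most two. For a map $W$ from $\R^k$ to a Banach space, write
$\ell(W)=G(We_i)$. We have $\ell(WA)\le\ell(W)\norm A$ for every map
$A$ between Euclidean spaces. See~\cite{TJbook} for these standard
facts.

Let $T_n(Z)$ and $C_n(Z)$ be the least constants such that
\[
 C_n(Z)^{-1}\Bigl(\sum_i\norm{z_i}^2\Bigr)^{1/2}\le G(z_i)
 \le T_n(Z)\Bigl(\sum_i\norm{z_i}^2\Bigr)^{1/2}
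\]
for all families of at most $n$ vectors in $Z$. We work with the
nondecreasing function
\[
 \tau(n)=\max\{T_n(X),T_n(X^*)\},\qquad \tau(1)=1.
\]
The identity
$\sum_i\pair{z_i}{z_i'}=\E\pair{\sum_i\gamma_iz_i}{\sum_i\gamma_iz_i'}$
and its analogue for signs show that, for at most $n$ vectors in $Z'$,
\begin{equation}\label{eq:cotype}
 \Bigl(\sum_i\norm{z_i'}^2\Bigr)^{1/2}
 \le\tau(n)\min\{G(z_i'),2R(z_i')\}.
\end{equation}

Tomczak-Jaegermann~\cite{TJ} proved that the $2$-summing norm of an
operator of rank at most $n$ can be computed on $n$ vectors, up to a
factor of two. If $\zeta_1,\ldots,\zeta_n\in\R^k$ have weak $\ell_2$
norm at most one, then $G(W\zeta_i)\le\ell(W)$. Hence
\eqref{eq:cotype} gives, for every $k$ and every $W:\R^k\to Z'$ of
rank at most $n$,
\begin{equation}\label{eq:rank}
 \Bigl(\sum_{i=1}^k\norm{We_i}^2\Bigr)^{1/2}
 \le\pi_2(W)\le2\tau(n)\ell(W).
\end{equation}
The Gaussian type~2 and cotype~2 constants of an $n$-dimensional
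space can likewise be computed on $n$ vectors, up to an absolute
factor~\cite{TJ}. With Kwapie\'n's theorem~\cite{Kwapien}, this gives
an absolute constant $C_0$ such that
\begin{equation}\label{eq:kwapien}
 d_n(X)\le C_0T_n(X)C_n(X)\le C_0\tau(n)^2.
\end{equation}
The first inequality is also how~\eqref{eq:near} follows from
Szankowski's theorem.

A space with the HAP has nontrivial type, and so is $K$-convex by
Pisier's theorem~\cite{PisierK}. If $X$ is $K$-convex, the projection
onto the span of the $\gamma_i$ is bounded on $L_2(X)$ and on
$L_2(X^*)$. Applying it to an almost norming function, we obtain a
constant $K=K(X)\ge1$ such that every finite family $(z_i)$ in $Z$
admits a family $(z_i')$ in $Z'$ with
\begin{equation}\label{eq:K}
 G(z_i')\le K,\qquad \Bigl|\sum_i\pair{z_i}{z_i'}\Bigr|\ge G(z_i).
\end{equation}
In particular $T_n(X^*)\le KC_n(X)$. As $T_n(X)$ and $C_n(X)$ are at
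most $d_n(X)$,
\begin{equation}\label{eq:tau-d}
 \tau(n)\le Kd_n(X).
\end{equation}

We need one estimate for quadratic forms. If $\xi$ is a standard
Gaussian vector in $\R^k$ and $A$ is a real $k\times k$ matrix, then
hypercontractivity~\cite[Theorem~5.10]{Janson} gives
\begin{equation}\label{eq:chaos}
 \bigl(\E|A\xi\cdot\xi-\tr A|^p\bigr)^{1/p}\le2p\norm A_{HS}
 \qquad(p\ge2),
\end{equation}
where $\norm A_{HS}$ is the Hilbert--Schmidt norm.

Finally, by Grothendieck's theorem~\cite{Grothendieck}, the AP fails
for a space $Y$ exactly when there are sequences $(y_i)$ in $Y$ and
$(y_i^*)$ in $Y^*$ with
\begin{equation}\label{eq:witness}
 \begin{gathered}
 \sum_i\norm{y_i^*}\norm{y_i}<\infty,\qquad \sum_iy_i^*(y_i)=1,\\
 \sum_iy_i^*(y)y_i=0\quad\text{for all }y\in Y.
 \end{gathered}
\end{equation}
The operator $y\mapsto f(y)z$ is denoted by $f\otimes z$.

\section{Biorthogonal systems under linear constraints}\label{sec:systems}

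In this section $X$ is $K$-convex, and $K$ is the constant
in~\eqref{eq:K}. We begin by dividing a family which almost attains a
type constant into groups that satisfy uniform estimates.

\begin{lemma}\label{lem:groups}
Let $r$ divide $N$, and choose $(Z,Z')$ so that $T_N(Z)=\tau(N)$. Put
\[
 t=\frac{\tau(N)}{4K\sqrt{1+\log N}},\qquad
 \delta=\frac{4\tau(2r)}t,
\]
and assume that $t>\tau(2r)$. Then there are an integer $k\ge1$ and
maps $U_\alpha:\R^k\to Z$ and $V_\alpha:\R^k\to Z'$,
$1\le\alpha\le r$, such that
\begin{gather}
 \sum_{i=1}^k\norm{U_\alpha e_i}^2
 =\sum_{i=1}^k\pair{U_\alpha e_i}{V_\alpha e_i}=1,\label{eq:normal}\\
 \ell(U_\alpha)\le\tau(N/r),\qquad\ell(V_\alpha)\le\delta.
 \label{eq:within}
\end{gather}
Moreover, for independent standard Gaussian vectors $\xi_\alpha$ in
$\R^k$ and every $J\subset\{1,\ldots,r\}$,
\begin{equation}\label{eq:across}
 \E\Bigl\|\sum_{\alpha\in J}V_\alpha\xi_\alpha\Bigr\|^2\le\frac{4r}{t^2}.
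\end{equation}
\end{lemma}

\begin{proof}
Choose at most $N$ nonzero vectors $z_i\in Z$ with
$\sum_i\norm{z_i}^2=1$ and $G(z_i)\ge\tau(N)/2$, and let $(z_i')$
satisfy~\eqref{eq:K}. Put $u_i=z_i/\norm{z_i}$ and
$c_i=|\pair{u_i}{z_i'}|$, and number the vectors so that $(c_i)$ is
nonincreasing. Then
\[
 \frac{\tau(N)}2\le\sum_i\norm{z_i}c_i\le\Bigl(\sum_ic_i^2\Bigr)^{1/2}.
\]
Since $\sum_{i\le N}1/i\le1+\log N$, some $m\le N$ satisfies
\[
 mc_m^2\ge\frac{\tau(N)^2}{4(1+\log N)}.
\]
For $i\le m$, put $v_i=z_i'/\pair{u_i}{z_i'}$. The contraction
principle gives
\[
 \norm{u_i}=\pair{u_i}{v_i}=1,\qquad
 G\bigl((v_i)_{i\le m}\bigr)\le\frac{2K}{c_m}\le\frac{\sqrt m}t.
\]
As $\norm{v_i}\ge1$, inequality~\eqref{eq:cotype} implies
$\tau(m)\ge t>\tau(2r)$. Thus $m>2r$.

Let $k=\lfloor m/(2r)\rfloor$, so that $m/(4r)\le k\le N/r$. Take $2r$
disjoint subsets of $\{1,\ldots,m\}$ with $k$ elements each. For
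$1\le\alpha\le2r$, let $U_\alpha$ and $V_\alpha$ send the basis of
$\R^k$ to the vectors $k^{-1/2}u_i$ and $k^{-1/2}v_i$ indexed by the
$\alpha$th subset, in the same order. Then~\eqref{eq:normal} holds and
$\ell(U_\alpha)\le\tau(k)\le\tau(N/r)$. Inequality~\eqref{eq:across}
holds for all $J\subset\{1,\ldots,2r\}$, since its left side is at
most $m/(kt^2)$.

Apply the Rademacher form of~\eqref{eq:cotype} to the $2r$ vectors
$V_\alpha\xi_\alpha$, square, and take expectations. By the symmetry
of the $\xi_\alpha$,
\[
 \sum_{\alpha=1}^{2r}\ell(V_\alpha)^2
 \le4\tau(2r)^2\,\frac{4r}{t^2}=r\delta^2.
\]
At least $r$ indices therefore satisfy $\ell(V_\alpha)\le\delta$. We
keep $r$ of them.
\end{proof}

The systems will be indexed by $I_n=\{0,1\}^n$, where $n\ge8$. Let
$b\in\{1,\ldots,8\}$. Two sequences in $I_n$ are said to lie on the
same \emph{$b$-line} if they agree at every position not congruent to
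$b$ modulo~8. The $b$-lines form a partition of $I_n$. If
$r=2^{\lceil n/8\rceil}$, each line has $r$ or $r/2$ points. For a
family of vectors $z=(z_s)_{s\in I_n}$, define
\[
 S_b(z)=\Bigl(\sum_{B\text{ a $b$-line}}
 \E\Bigl\|\sum_{s\in B}\varepsilon_sz_s\Bigr\|^2\Bigr)^{1/2}.
\]
This is a norm on such families.

We call an integer $r\ge3$ a \emph{growth scale} of $X$ if there is an
integer $j$ with $1\le j\le\log r$ and
\begin{equation}\label{eq:growth}
 \tau(r^j)\ge(\log r)^4\max\{\tau(r^{j-1}),\tau(r^9)^2\}.
\end{equation}
The following proposition is the main step of the proof. The
subspaces $E$ and $F$ in it are arbitrary, and no projection onto
either of them is used.

\begin{proposition}\label{prop:systems}
There is $n_0\ge8$, depending only on $K$, with the following
property. Suppose that $n\ge n_0$ and that $r=2^{\lceil n/8\rceil}$ is
a growth scale of $X$. Let $c\in\{1,\ldots,8\}$, and let $E\subset X$
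and $F\subset X^*$ have dimension at most $2^{n+3}$. Then there is a
biorthogonal system $(x_s,x_s^*)_{s\in I_n}$ in $X\times X^*$ such
that every $x_s$ is annihilated by $F$, every $x_s^*$ vanishes on $E$,
and
\begin{equation}\label{eq:systems}
 S_c(x^*)\le n^{-2}2^{n/2},\qquad S_b(x)\le2^{n/2}\quad(b\ne c).
\end{equation}
\end{proposition}

\begin{proof}
Take $j$ as in~\eqref{eq:growth}, and put $N=r^j$ and $a=\tau(N/r)$.
Let $t$ and $\delta$ be as in Lemma~\ref{lem:groups}. Since
$1+\log N\le4(\log r)^2$, condition~\eqref{eq:growth} gives
\begin{equation}\label{eq:small}
 \frac at\le\frac{8K}{(\log r)^3},\qquad
 \delta\le\tau(r^9)\delta\le\frac{32K}{(\log r)^3}.
\end{equation}
For large $n$ we have $\delta<4$, so the lemma supplies a pair
$(Z,Z')$ and maps $U_\alpha,V_\alpha$. Let $E_0\subset Z$ and
$E_0'\subset Z'$ denote $E$ and $F$, taken in the appropriate order.

\smallskip
We first check that the pairing within a group is stable under
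perturbations of small rank. Define a real matrix $M_\alpha$ by
\[
 M_\alpha\xi\cdot\zeta=\re\pair{U_\alpha\xi}{V_\alpha\zeta}
 \qquad(\xi,\zeta\in\R^k).
\]
By~\eqref{eq:normal}, $\tr M_\alpha=1$. With $\xi$ standard Gaussian,
\begin{equation}\label{eq:HS}
 \norm{M_\alpha}_{HS}^2
 =\sum_i\E\bigl|\re\pair{U_\alpha e_i}{V_\alpha\xi}\bigr|^2
 \le\ell(V_\alpha)^2\le\delta^2.
\end{equation}
If $Q$ is an orthogonal projection on $\R^k$ of rank at most $r^9$,
then \eqref{eq:normal}, the Cauchy--Schwarz inequality,
and~\eqref{eq:rank} give
\begin{equation}\label{eq:trace-loss}
 |\tr(QM_\alpha)|
 =\Bigl|\re\sum_i\pair{U_\alpha e_i}{V_\alpha Qe_i}\Bigr|
 \le2\tau(r^9)\delta\le\frac14.
\end{equation}
The last inequality holds for large $n$ by~\eqref{eq:small}.

\smallskip
Next we assign a group to each $s\in I_n$. Let $h=\lceil n/8\rceil$,
and identify $\{1,\ldots,r\}$ with $\mathbb Z_2^h$. Write
$s^{(b)}=(s_b,s_{b+8},\ldots)\in\mathbb Z_2^h$, with a zero appended
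if necessary, and put
\[
 \chi(s)=s^{(c)}\quad\text{if }Z=X,\qquad
 \chi(s)=\sum_{b\ne c}s^{(b)}\quad\text{if }Z=X^*.
\]
In the first case, $\chi$ is injective on each $c$-line and constant
on each $b$-line with $b\ne c$. In the second case, it is constant on
each $c$-line and injective on each $b$-line with $b\ne c$.

Order $I_n$ linearly, and let $(\xi_s)_{s\in I_n}$ be independent
standard Gaussian vectors in $\R^k$. We define $z_s\in Z$ and
$z_s'\in Z'$ recursively. Let $P_s$ be the orthogonal projection onto
the space of those $\zeta\in\R^k$ for which
\begin{itemize}
\item $U_{\chi(s)}\zeta$ pairs to zero with $E_0'$ and with all
$z_u'$, $u<s$;
\item $V_{\chi(s)}\zeta$ pairs to zero with $E_0$ and with all $z_u$,
$u<s$.
\end{itemize}
Then set
\[
 z_s=U_{\chi(s)}P_s\xi_s,\qquad z_s'=V_{\chi(s)}P_s\xi_s.
\]
These vectors annihilate $E_0'$ and $E_0$, respectively, and
$\pair{z_s}{z_u'}=0$ whenever $s\ne u$. The projection $P_s$ is a
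Borel function of $(\xi_u)_{u<s}$. Each scalar condition amounts to at
most two real conditions, so, for large $n$,
\[
 \operatorname{rank}(I-P_s)\le4(2^{n+3}+2^n)\le36r^8\le r^9.
\]

Condition on $(\xi_u)_{u<s}$. Then
$\re\pair{z_s}{z_s'}=A\xi_s\cdot\xi_s$ for the fixed matrix
$A=P_sM_{\chi(s)}P_s$. By~\eqref{eq:HS} and~\eqref{eq:trace-loss},
$\norm A_{HS}\le\delta$ and $\tr A\ge3/4$. Using~\eqref{eq:chaos} with
$p=(\log r)^2$, we get, for large $n$,
\[
 \mathbb P\bigl(\re\pair{z_s}{z_s'}<\tfrac12\bigr)
 \le(8p\delta)^p\le\Bigl(\frac{256K}{\log r}\Bigr)^p\le e^{-(\log r)^2}.
\]
There are at most $r^8$ indices. Hence, for large $n$, the event
\begin{equation}\label{eq:diagonal}
 |\pair{z_s}{z_s'}|\ge\tfrac12\qquad\text{for all }s\in I_n
\end{equation}
has probability at least $3/4$.

\smallskip
To estimate the sums along lines, put
$\widetilde\xi_s=(2P_s-I)\xi_s$. The matrix $2P_s-I$ is orthogonal and
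depends only on the earlier variables. Thus $\widetilde\xi_s$ is
standard Gaussian conditionally on $(\xi_u)_{u<s}$, and the families
$(\widetilde\xi_s)$ and $(\xi_s)$ have the same law. Since
$P_s\xi_s=(\xi_s+\widetilde\xi_s)/2$, convexity and symmetry give, for
every $B\subset I_n$ and all fixed signs,
\[
 \E\Bigl\|\sum_{s\in B}\varepsilon_sz_s\Bigr\|^2
 \le\E\Bigl\|\sum_{s\in B}U_{\chi(s)}\xi_s\Bigr\|^2,
\]
and the same inequality with $z_s'$ and $V_{\chi(s)}$. By
\eqref{eq:within} and~\eqref{eq:across}, and because there are at most
$2^{n+1}/r$ lines in each direction,
\[
 \begin{aligned}
 \E S_b(z)^2&\le2^na^2
 &&\text{if $\chi$ is constant on the $b$-lines},\\
 \E S_b(z')^2&\le8\cdot2^nt^{-2}
 &&\text{if $\chi$ is injective on the $b$-lines}.
 \end{aligned}
\]
This is one estimate for each of the eight values of $b$. By Markov's
inequality, with probability at least $1/2$ none of these eight random
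variables exceeds $16$ times its bound. Fix an outcome for which this
and~\eqref{eq:diagonal} both hold.

Put $z_s''=z_s'/\pair{z_s}{z_s'}$. In the directions where $\chi$ is
constant we have $S_b(z)\le4a2^{n/2}$. In the other directions, the
contraction principle gives
$S_b(z'')\le4S_b(z')\le48t^{-1}2^{n/2}$. Let
$(x_s,x_s^*)=(z_s,z_s'')$ if $Z=X$, and $(x_s,x_s^*)=(z_s'',z_s)$ if
$Z=X^*$. In both cases we have a biorthogonal system with the required
annihilation properties, and
\[
 S_c(x^*)\max_{b\ne c}S_b(x)\le192\,\frac at\,2^n.
\]
Since $\log r\ge(n\log2)/8$, the first estimate in~\eqref{eq:small}
shows that the right side is at most $n^{-2}2^n$ for large $n$.
Replacing $(x_s,x_s^*)$ by $(\lambda x_s,\lambda^{-1}x_s^*)$ for a
suitable $\lambda>0$ gives~\eqref{eq:systems}.
\end{proof}

\section{A subspace without the approximation property}\label{sec:subspace}

We now join the systems along the binary tree. The use of transverse
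partitions is due to Szankowski~\cite{Szankowski}, and the telescoping
of traces goes back to Enflo~\cite{Enflo}. The systems need only be
mutually biorthogonal, and they are not required to form a Schauder
decomposition. Euclidean blocks are treated in the same way
in~\cite[Corollary~3.4]{CCSS}.

\begin{proposition}\label{prop:subspace}
Let $X$ be $K$-convex. If every sufficiently large power of two is a
growth scale of $X$, then $X$ has a subspace without the AP.
\end{proposition}

\begin{proof}
Choose $n_1$ so that Proposition~\ref{prop:systems} applies to every
$n\ge n_1$. Consider the triples
\[
 \pi=(n,i,\sigma),\qquad n\ge n_1,\quad i\in\{0,1\},\quad\sigma\in\{-1,1\},
\]
and call $n$ the level of $\pi$. Number the eight possible values of
$(n\bmod2,i,\sigma)$, and let $c(\pi)\in\{1,\ldots,8\}$ be the number
belonging to $\pi$. If $\pi\ne\pi'$ and their levels differ by at most
one, then $c(\pi)\ne c(\pi')$.

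List the triples in order of increasing level. For each $\pi$ in turn,
apply Proposition~\ref{prop:systems} with $c=c(\pi)$, taking for $E$
and $F$ the spans of all the vectors and of all the functionals
already chosen. At level $n$ their dimensions are at most
$4\sum_{k\le n}2^k\le2^{n+3}$. We obtain families
$x_\pi=(x_{\pi,s})_{s\in I_n}$ and $x_\pi^*=(x_{\pi,s}^*)_{s\in I_n}$
which satisfy~\eqref{eq:systems} and together form a single
biorthogonal system.

Let $W$ be the space of finitely supported scalar functions on
$\bigcup_{n\ge n_1}I_n$. Denote its unit vectors by $e_s$, and let
$\Pi_n$ be the coordinate projection corresponding to $I_n$. For
$\pi=(n,i,\sigma)$ and $s\in I_n$, write $si\in I_{n+1}$ for $s$
followed by $i$, and put
\[
 w_{\pi,s}=e_s+\sigma e_{si},\qquad
 \varphi_{\pi,s}(w)=w(s)-\sigma w(si)\quad(w\in W).
\]
Define $\Lambda:W\to X$ by the finite sum
\[
 \Lambda w=\sum_{\pi,s}\varphi_{\pi,s}(w)x_{\pi,s},
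\]
and let $Y$ be the closure of $\Lambda(W)$. Biorthogonality gives
\begin{equation}\label{eq:read}
 x_{\pi,s}^*(\Lambda w)=\varphi_{\pi,s}(w).
\end{equation}
In what follows the functionals are restricted to $Y$. For $\pi$ of
level $n$, define a finite-rank operator on $Y$ by
\[
 A_\pi=2^{-n-2}\sum_{s\in I_n}x_{\pi,s}^*\otimes\Lambda w_{\pi,s}.
\]

We first find a representation of $A_\pi$ with small nuclear sum. Fix
$\pi=(n,i,\sigma)$ and write $c=c(\pi)$. For $\pi'=(n',i',\sigma')$,
\begin{equation}\label{eq:incidence}
 \varphi_{\pi',s'}(w_{\pi,s})=
 \begin{cases}
 1-\sigma\sigma'\delta_{ii'},&n'=n,\ s'=s,\\
 \sigma,&n'=n+1,\ s'=si,\\
 -\sigma',&n'=n-1,\ s'i'=s,\\
 0,&\text{otherwise}.
 \end{cases}
\end{equation}
All these numbers vanish when $\pi'=\pi$. Hence at most eleven triples
$\pi'$ contribute to $\Lambda w_{\pi,s}$, and each of them has
$c(\pi')\ne c$. For a fixed $\pi'$, the correspondence $s\mapsto s'$
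in~\eqref{eq:incidence} is an injection defined on a subset of $I_n$.
Two points of its domain lie on the same $c$-line if and only if their
images do. The coefficients are real and have modulus at most two.
The contraction principle and~\eqref{eq:systems} therefore give
\[
 S_c\bigl((\Lambda w_{\pi,s})_{s\in I_n}\bigr)
 \le11\cdot2\cdot2^{(n+1)/2}\le32\cdot2^{n/2}.
\]
Averaging over signs on each line, we have
\begin{equation}\label{eq:representation}
 A_\pi=2^{-n-2}\sum_{B\text{ a $c$-line}}\E
 \Bigl(\sum_{s\in B}\varepsilon_sx_{\pi,s}^*\Bigr)\otimes
 \Bigl(\sum_{s\in B}\varepsilon_s\Lambda w_{\pi,s}\Bigr).
\end{equation}
This is a finite sum of terms $f\otimes y$ with $f\in Y^*$ and
$y\in Y$. Each term satisfies $f(y)=0$, by~\eqref{eq:read} and the
case $\pi'=\pi$ of~\eqref{eq:incidence}. By the Cauchy--Schwarz
inequality, the sum of the products $\norm f\norm y$ is at most
\begin{equation}\label{eq:cost}
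 2^{-n-2}\cdot n^{-2}2^{n/2}\cdot32\cdot2^{n/2}=8n^{-2}.
\end{equation}
There are four triples at each level, so these bounds are summable
over $\pi$.

It remains to identify $\sum_\pi A_\pi$. For $w\in W$,
\[
 \sum_{\sigma=\pm1}\bigl(w(s)-\sigma w(si)\bigr)(e_s+\sigma e_{si})
 =2\bigl(w(s)e_s-w(si)e_{si}\bigr).
\]
Summing over $i$ and $s\in I_n$ and using~\eqref{eq:read}, we obtain
\[
 \sum_{\pi\text{ of level }n}A_\pi\Lambda w
 =2^{-n}\Lambda\Pi_nw-2^{-n-1}\Lambda\Pi_{n+1}w.
\]
As $w$ is finitely supported, it follows that
$\sum_\pi A_\pi\Lambda w=2^{-n_1}\Lambda\Pi_{n_1}w$. For
$s\in I_{n_1}$, let
\[
 f_s=\tfrac12\bigl(x_{(n_1,0,1),s}^*+x_{(n_1,0,-1),s}^*\bigr).
\]
Then $f_s(\Lambda w)=w(s)$. Consequently the identity
\begin{equation}\label{eq:zero}
 2^{-n_1}\sum_{s\in I_{n_1}}f_s\otimes\Lambda e_s-\sum_\pi A_\pi=0
\end{equation}
holds on $\Lambda(W)$, and by continuity on $Y$. Substitute
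\eqref{eq:representation} into~\eqref{eq:zero}. By~\eqref{eq:cost},
the result is a nuclear representation of the zero operator on $Y$.
The sum of its diagonal values is
$2^{-n_1}\sum_sf_s(\Lambda e_s)=1$. Thus~\eqref{eq:witness} holds, and
$Y$ fails the AP.
\end{proof}

\section{Spaces with large Euclidean distances}\label{sec:examples}

The examples are sums of the kind introduced by
Johnson~\cite{Johnson}. Sums of finite-dimensional spaces are also
treated in~\cite{JStrace} by the method of $\Gamma$-spaces, and we do
not claim that the HAP in the next lemma is new. We give a short
direct proof for the parameters that we need.

\begin{lemma}\label{lem:examples}
Let $(m_k)_{k\ge0}$ be integers with $m_0\ge e^4$ and
$m_k\ge2m_{k-1}$. For $k\ge1$, put
\[
 \theta_k=\frac1{\log m_{k-1}},\qquad\frac1{p_k}=\frac12+\theta_k,
\]
and let $X=\bigl(\bigoplus_{k\ge1}\ell_{p_k}^{m_k}\bigr)_2$. Then $X$
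is reflexive and has cotype~2, a $1$-unconditional basis, and the HAP.
Moreover, there is an absolute constant $C$ such that
\begin{equation}\label{eq:distances}
 D_n\le d_n(X)\le CD_n,\qquad\text{where }
 D_n=\sup_{k\ge1}\min\{n,m_k\}^{\theta_k}.
\end{equation}
\end{lemma}

\begin{proof}
Since $4/3\le p_k<2$, the first three properties are clear. The lower
bound in~\eqref{eq:distances} follows from
$d(\ell_{p_k}^m,\ell_2^m)=m^{\theta_k}$ and the monotonicity of
$d_n(X)$. The same formula gives
$T_n(\ell_{p_k}^{m_k})\le m_k^{\theta_k}$, and the inequality
$G(z_i)\le(\sum_i\norm{z_i}^{p_k})^{1/p_k}$ in $\ell_{p_k}$ gives
$T_n(\ell_{p_k}^{m_k})\le n^{\theta_k}$. Hence $T_n(X)\le D_n$. The
upper bound now follows from~\eqref{eq:kwapien} and cotype~2.

Suppose that a subspace $Y\subset X$ fails the AP, and take sequences
satisfying~\eqref{eq:witness}. After discarding zero terms and
rescaling, we may assume that $\norm{y_i}=\norm{y_i^*}$. Then
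$\mathbf y=(y_i)$ belongs to $\ell_2(Y)$, and
$\Phi((z_i))=\sum_iy_i^*(z_i)$ is a bounded functional on $\ell_2(Y)$
with $\Phi(\mathbf y)=1$.

Fix $k\ge1$. Let $H_k\subset\ell_2$ consist of the sequences
$(x^*(y_i))_i$, where $x^*$ ranges over the span of the coordinate
functionals of the first $k$ summands of $X$. Its dimension $\rho$ is
at most $m_1+\dots+m_k\le m_k^2$. Choose an orthonormal basis
$h_l=(x_l^*(y_i))_i$, $1\le l\le\rho$, of $H_k$. For any Banach space
$V$, the orthogonal projection onto $H_k$ acts on $\ell_2(V)$ by
\[
 (Q_k\mathbf v)_i=\sum_{l=1}^\rho h_l(i)\sum_{u}\overline{h_l(u)}\,v_u.
\]
In particular $(Q_k\mathbf y)_i=\sum_lx_l^*(y_i)w_l$ for certain
$w_l\in Y$. By~\eqref{eq:witness},
\[
 \Phi(Q_k\mathbf y)=\sum_{l=1}^\rho x_l^*\Bigl(\sum_iy_i^*(w_l)y_i\Bigr)=0.
\]

The norm of $Q_k$ is at most $\rho$ on every $\ell_2(V)$, and at most
one when $V$ is a Hilbert space. We interpolate between
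$\ell_2(\ell_1^{m_j})$ and $\ell_2(\ell_2^{m_j})$, passing to complex
scalars if necessary. For $j>k$, this bounds the norm of $Q_k$ on
$\ell_2(\ell_{p_j}^{m_j})$ by
\[
 \rho^{2\theta_j}\le m_k^{4/\log m_k}=e^4.
\]
Let $\mathbf y^{(j)}\in\ell_2(\ell_{p_j}^{m_j})$ be the components of
$\mathbf y$. By the choice of $H_k$, we have
$Q_k\mathbf y^{(j)}=\mathbf y^{(j)}$ for $j\le k$. Therefore
\[
 \norm{Q_k\mathbf y-\mathbf y}^2
 \le(1+e^4)^2\sum_{j>k}\|\mathbf y^{(j)}\|^2\longrightarrow0.
\]
This gives $\Phi(\mathbf y)=0$, a contradiction.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $X$ has the HAP, it is $K$-convex. By
Proposition~\ref{prop:subspace}, infinitely many powers of two are not
growth scales. For such an $r$, inequality~\eqref{eq:growth} fails for
every $1\le j\le\log r$. Induction on $j$, starting from $\tau(1)=1$,
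gives
\[
 \tau(r^j)\le(\log r)^{4j}\tau(r^9)^2\qquad(0\le j\le\log r).
\]
By~\eqref{eq:kwapien} and~\eqref{eq:tau-d}, there is a constant $C_X$
such that, for infinitely many $r$,
\begin{equation}\label{eq:main}
 \log d_{r^j}(X)\le4\log d_{r^9}(X)+8j\log\log r+C_X
 \qquad(1\le j\le\log r).
\end{equation}

Fix $\eta>0$. For large $r$ satisfying~\eqref{eq:main}, take
\[
 j=\Bigl\lceil\frac{\eta\log r}{\log\log r}\Bigr\rceil,\qquad n=r^j.
\]
By~\eqref{eq:near} and~\eqref{eq:main},
$\log d_n(X)\le(8\eta+o(1))\log r$. On the other hand,
\[
 \log n\,\log\log n\ge j\log r\,\log\log r\ge\eta(\log r)^2.
\]
The lower limit in the theorem is therefore at most $8\sqrt\eta$. Let
$\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
We choose the integers in Lemma~\ref{lem:examples} recursively. The
number $\theta_k$ depends only on $m_{k-1}$. We may thus take
$m_k\ge2m_{k-1}$ so large that $\eta_n\le\sqrt{\theta_k}$ for all
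$n\ge m_k$. If $k\ge1$ and $m_k\le n\le m_{k+1}$, then
\eqref{eq:distances} gives
\[
 \log d_n(X)\ge\max\Bigl\{\theta_k\log m_k,\frac{\log n}{\log m_k}\Bigr\}
 \ge\sqrt{\theta_k\log n}\ge\eta_n\sqrt{\log n}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:gap}
The factor $\log\log n$ in Theorem~\ref{thm:main} comes from the power
of $\log r$ in~\eqref{eq:growth}. Our construction needs such a power
because the dimension only doubles from one level to the next, while
the bounds~\eqref{eq:cost} must be summable. Lowering the power would
not change the theorem. We do not know whether the condition
$d_n(X)\ge\exp(c\sqrt{\log n})$ for all large $n$ already forces a
subspace without the AP.
\end{remark}

Inequality~\eqref{eq:main} is sharp at the level of the exponents
$\alpha(X)$ and $\beta(X)$ defined in the introduction.

\begin{corollary}\label{cor:exponents}
If $X$ has the HAP, then $\alpha(X)\le\beta(X)/(1+\beta(X))$. For every
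$\beta\in[0,1]$ there is a space $X$ with the HAP such that
$\beta(X)=\beta$ and $\alpha(X)=\beta/(1+\beta)$.
\end{corollary}

\begin{proof}
When $\beta(X)=1$, the inequality follows from Theorem~\ref{thm:main}.
Otherwise, fix $b$ with $\beta(X)<b<1$, and use~\eqref{eq:main} with
$j=\lceil(\log r)^b\rceil$. For $n=r^j$ we obtain
\[
 \log d_n(X)\le(\log r)^{b+o(1)},\qquad\log n\ge(\log r)^{1+b}.
\]
Hence $\alpha(X)\le b/(1+b)$, and we let $b$ decrease to $\beta(X)$.

For $\beta=0$, equality holds in $\ell_2$. For $\beta=1$, apply
Theorem~\ref{thm:example} with $\eta_n=1/\log\log n$ for large $n$.
Then $\alpha(X)\ge1/2$, and the inequality just proved forces
$\beta(X)=1$ and $\alpha(X)=1/2$.

Let $0<\beta<1$. In Lemma~\ref{lem:examples}, take $m_0$ large and
\[
 m_{k+1}=\bigl\lceil\exp\bigl(L_k^{1/(1-\beta)}\bigr)\bigr\rceil,
 \qquad\text{where }L_k=\log m_k.
\]
Then $L_k\sim L_{k+1}^{1-\beta}$ and $\theta_kL_k\sim L_k^\beta$.
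By~\eqref{eq:distances}, for $m_k\le n\le m_{k+1}$ the number
$\log d_n(X)$ is comparable, uniformly in $k$ and $n$, to
\[
 \max\Bigl\{L_k^\beta,\frac{\log n}{L_k}\Bigr\}.
\]
This maximum is $O((\log n)^\beta)$ and equals $(\log n)^\beta$ at
$n=m_k$, so $\beta(X)=\beta$. It is also at least the weighted
geometric mean
\[
 (L_k^\beta)^{1/(1+\beta)}\Bigl(\frac{\log n}{L_k}\Bigr)^{\beta/(1+\beta)}
 =(\log n)^{\beta/(1+\beta)}.
\]
Thus $\alpha(X)\ge\beta/(1+\beta)$, and equality follows from the
first part.
\end{proof}

Our last consequence concerns countable sums; compare
\cite[Question~9]{JS}. It also shows that the hypothesis $X=\ell_2(Z)$
cannot be omitted from the theorem of Anisca and Chlebovec.

\begin{corollary}\label{cor:l2}
There is a Banach space $X$ of cotype~2 with the HAP such that
$d_n(X)$ grows faster than every power of $\log n$. For this space,
$\ell_2(X)$ fails the HAP.
\end{corollary}

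\begin{proof}
Apply Theorem~\ref{thm:example} with $\eta_n=(\log n)^{-1/4}$ for
$n\ge2$. The space $\ell_2(X)$ has cotype~2, and
$d_n(\ell_2(X))\ge d_n(X)\ge\exp((\log n)^{1/4})$ for all large $n$.
By~\cite[Theorem~1.1]{AC}, as stated in the introduction, $\ell_2(X)$
has a subspace without the AP.
\end{proof}

\end{document}
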